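\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\diam}{diam}
\begin{document}

\title{The scaling limit of random walk\\on Mandelbrot percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Random walk on the clusters of planar Mandelbrot percolation is shown to converge, along the full sequence of approximations, to a diffusion determined by the fractal. This holds for every subdivision number when the retention probability is close to one, and for every retention probability above the site percolation threshold when the subdivision number is large. The effective resistances and counting measures also converge, the limiting energy is characterised up to a constant, and the Hausdorff dimension of a cluster in its resistance metric is identified. No finite-dimensional recursion is available for these sets. It is replaced by a homogenisation estimate that reduces any given ellipticity ratio to a fixed one, and this estimate yields both tightness and uniqueness.
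\end{abstract}

\section{Introduction}

To do analysis on a random recursive fractal one first needs an energy, or a resistance metric, on it. Croydon \cite{Cro07} built such a metric on a dendrite from a multiplicative cascade $(w(i))$, and gave conditions under which its Hausdorff dimension solves $E\sum_i w(i)^\alpha=1$. Resistances on a tree add along paths, so their convergence is a martingale problem. For the random gaskets of Hambly \cite{Ham}, cells meet at finitely many points, and the approximating networks can be made exactly compatible. Neither device is available when cells meet along infinite sets. Here we treat the basic example of that kind, Mandelbrot's fractal percolation \cite{Man}, which is the cascade whose factors take the values 0 and 1.

Fix an integer $M\geq2$ and $p\in(0,1)$. Divide $[0,1]^2$ into $M^2$ equal closed squares, retain each independently with probability $p$, and repeat inside every retained square. Let $K_n$ be the union of the squares retained at level $n$, and let $K:=\bigcap_nK_n$. In each square of $K_n$, draw the cross that joins the midpoints of opposite sides. The union $G_n$ of these crosses is an electrical network, in which a wire of length $M^{-n}$ has resistance one. Its vertices are the centres of the squares, two being adjacent when their squares share a side.

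Let $\cC$ be any measurably chosen component of $K$ with more than one point. Statements about $\cC$ are made on the event that such a component exists. Almost surely $K$ contains no corner of a square, so the crosses of the squares of $K_n$ that meet $\cC$ lie in one component $\cC_n$ of $G_n$. The unions of the squares of $\cC_n$ decrease to $\cC$, and hence $\cC_n\to\cC$ in the Hausdorff metric. Write $R_n$ for effective resistance on $\cC_n$, $\mu_n$ for counting measure on its vertices, and $X^n$ for the walk that crosses each edge at rate one.

We assume throughout that one of the following holds. Here $p_c$ is the threshold for site percolation on $\mathbb{Z}^2$, and $p_1(M)<1$ and $M_0(p)<\infty$ are determined by the proofs.
\smallskip

\noindent{\bf (A)} $M\geq2$ and $p_1(M)<p<1$.

\noindent{\bf (B)} $p_c<p<1$ and $M\geq M_0(p)$.
\smallskip

\noindent The threshold for the existence of $\cC$ \cite{CCD} tends to $p_c$ as $M\to\infty$ \cite{CC}, so $p_c$ cannot be lowered in (B). We prove that there are deterministic sequences with $a_{n+1}/a_n\to\rho\geq1/p$ and $b_{n+1}/b_n\to\lambda>1$ such that, in probability,
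\[
a_n^{-1}R_n\to R,\qquad b_n^{-1}\mu_n\to\mu,\qquad
\mathrm{Law}\big((X^n_{a_nb_nt})_{t\geq0}\big)\to\mathrm{Law}(X),
\]
the laws being quenched. Here $R$ is a resistance metric on $\cC$ inducing the Euclidean topology, $\mu$ has support $\cC$, and $X$ is the associated diffusion (Theorems \ref{thmR}, \ref{thmmu} and \ref{thmX}). The Hausdorff dimension $\alpha$ of $(\cC,R)$ solves $\lambda\rho^{-\alpha}=1$, which is the counterpart of the formula for trees (Theorem \ref{thmdim}). The measure $\mu$ has to be constructed separately, since $\cC$ has smaller dimension than $K$ \cite{BCJM}.

We know of no earlier construction in the literature of a diffusion on $\cC$. On the deterministic Sierpi\'nski carpet, existence is due to Barlow and Bass \cite{BB}, uniqueness to Barlow, Bass, Kumagai and Teplyaev \cite{BBKT}, and convergence of resistances to Cao and Chen \cite{CaoChen1}. Carpets with a single random pattern per level were studied in \cite{HKKZ}, and carpets with random weights at the smallest scale in \cite{CaoChen2}. Those sets have exact local reflection symmetries, which $K$ lacks. The closest results for a fractal that is random at every location and scale are those of Miller and Yuan \cite{MY} on conformal loop ensemble gaskets, and of \DJ ankovi\'c, Markering, Miller and Yuan \cite{DMMY} on critical percolation. There, uniqueness rests on the theory of SLE.

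Section \ref{secen} contains deterministic tools, among them versions of the localisation of $\Gamma$-limits \cite{DM,Mosco} and of Lebesgue's truncation inside circuits. Section \ref{secren} proves the renormalisation estimate, using the observation of Dal Maso and Modica \cite{DMM} that independence makes a large-scale limit deterministic. In Section \ref{secuniq} we combine it with the subtraction of one energy from another, an idea of \cite{BBKT}. The use of independent annuli and of conditionally independent copies follows Gwynne and Miller \cite{GM}. Section \ref{secres} deals with resistances. Section \ref{secmeas} obtains the measure from a simple expansion of lace type \cite{Slade}; see \cite{GPS} for the corresponding measure in critical percolation. Dimensions are computed in Section \ref{secdim}.

The argument does not reach the connectivity threshold for a fixed $M$, and it gives no closed formula for $\rho$ or $\lambda$.

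\section{Energies in the plane}\label{secen}

An {\it energy carried by} a compact set $Y\subset\mathbb{R}^2$ is a map $\cE:C(\mathbb{R}^2)\to[0,\infty]$ with the following properties. It depends only on $u|_Y$ and is lower semicontinuous for uniform convergence on $Y$. Its domain $\cF:=\{\cE<\infty\}$ is dense, and is closed under composition with $C^1$ functions $F$ of several variables. Finally, $\cE(u)=\Gamma(u,u)(Y)$ for a symmetric bilinear map $\Gamma$ from $\cF^2$ to signed measures on $Y$, such that $\Gamma(u):=\Gamma(u,u)\geq0$ and
\[
\Gamma(F(u_1,\dots,u_r),v)=\sum_i\partial_iF(u_1,\dots,u_r)\,\Gamma(u_i,v).
\]
We identify continuous functions on $Y$ with their extensions. The chain rule gives
\begin{equation}\label{gamma}
2\int f\,d\Gamma(u,v)=\cE(u,fv)+\cE(v,fu)-\cE(f,uv),
\end{equation}
so $\cE$ determines $\Gamma$. Any two disjoint closed sets are separated by a function in $\cF$, with values in $[0,1]$, that equals 0 on one and 1 on the other. We write $F_\eta$ for a $C^1$ function vanishing on $[-\eta,\eta]$, with $0\leq F_\eta'\leq1$ and $|F_\eta(t)-t|\leq2\eta$.

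\begin{lemma}\label{basic}
(a) If $u,v\in\cF$, then $\Gamma(u)=\Gamma(v)$ on $\{u=v\}$.\\
(b) If $u_1,\dots,u_r\in\cF$ and $v\in C(Y)$ agrees at each point with some $u_i$, then $v\in\cF$.\\
(c) Let $\cE'$ be an energy with $t_-\cE\leq\cE'\leq t_+\cE$, where $0<t_-\leq t_+<\infty$. Then $t_-\Gamma(u)\leq\Gamma'(u)\leq t_+\Gamma(u)$. For $t<t_-$, the form $\cE'-t\cE$ with domain $\cF$ is an energy.
\end{lemma}
\begin{proof}
Lower semicontinuity gives $\cE(f)\leq\liminf_{\eta\to0}\cE(F_\eta(f))\leq\Gamma(f)(\{f\neq0\})$. Take $f=u-v$ and use Cauchy--Schwarz to obtain (a).

For (b), induct on $r$, assuming as we may that $u_r=0$. Let $\chi\in\cF$, $0\leq\chi\leq1$, equal 1 on $\{|v|\geq\eta\}$ and 0 on $\{v=0\}$. Then $\chi v$ agrees everywhere with one of $\chi u_1,\dots,\chi u_{r-1}$, so $F_\eta(v)=F_\eta(\chi v)\in\cF$. By (a) its energy is at most $\sum_i\cE(u_i)$. Let $\eta\to0$.

The first claim of (c) follows on letting $s\to\infty$ in the identity
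\[\cE(f\cos su)+\cE(f\sin su)=\cE(f)+s^2\int f^2d\Gamma(u).\]
It remains to check that $\cE'':=\cE'-t\cE$ is lower semicontinuous. If $u_n\to u$ and $\cE''(u_n)\leq s$, then by Mazur's lemma some convex combinations $v_n\to u$ are $\cE''$-Cauchy. They are $\cE$-Cauchy, so $\cE(v_n-u)\to0$ by lower semicontinuity of $\cE$. Thus $\cE''(u)\leq s$.
\end{proof}

Recall that $\cE_n$ {\it $\Gamma$-converges} to $\cE$ if $\cE(u)\leq\liminf\cE_n(u_n)$ whenever $u_n\to u$ uniformly, and each $u$ has a {\it recovery sequence} $u_n\to u$ with $\cE_n(u_n)\to\cE(u)$.

\begin{lemma}\label{limit}
Suppose that energies $\cE_n$ carried by $Y$ $\Gamma$-converge to $\cE$. Then the domain of $\cE$ is closed under $C^1$ compositions. If it is dense, then $\cE$ is an energy, and $\Gamma_n(u_n)\to\Gamma(u)$ weakly along recovery sequences. Moreover, $\Gamma(u)(O)\leq\liminf\Gamma_n(v_n)(O)$ whenever $O$ is open and $v_n\to u$ with bounded energy.
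\end{lemma}
\begin{proof}
The first claim follows from the chain rule for $\cE_n$, and $\cE$ is quadratic \cite[Theorem 11.10]{DM}. Let $u_n$ be a recovery sequence, and let $v_n\to v$ have bounded energy. Expanding $\cE(u+tv)\leq\liminf\cE_n(u_n+tv_n)$ for small $t$ of either sign shows that $\cE_n(u_n,v_n)\to\cE(u,v)$. By (\ref{gamma}), with $f$ replaced by a recovery sequence $f_n$, the measures $\Gamma_n(u_n,v_n)$ therefore have a weak limit $\Gamma(u,v)$ when $v_n$ is also a recovery sequence. If $z_n\to0$ with bounded energy, then
\[\int f_n\,d\Gamma_n(u_n,z_n)=\cE_n(u_n,f_nz_n)-\int z_n\,d\Gamma_n(u_n,f_n)\to0.\]
So the limit is the same for every $v_n\to v$ of bounded energy. This transfers bilinearity and the chain rule to $\Gamma$. For the last claim, use $\Gamma_n(v_n)\geq2\Gamma_n(u_n,v_n)-\Gamma_n(u_n)$.
\end{proof}

Random energies always have subsequential limits. Indeed, $\inf_v\{\cE_n(v)+l\sup_Y|u-v|\}$ is $l$-Lipschitz in $u$ and vanishes at $u=0$. Its convergence for all $l\in\mathbb{N}$ and a countable dense set of $u$ implies $\Gamma$-convergence \cite[Chapter 9]{DM}. By Skorokhod's theorem, countably many sequences of random energies can thus be made to $\Gamma$-converge almost surely along a subsequence, jointly with countably many other tight sequences. Independence and invariance in law pass to the limit. The same applies to restrictions to $C_c(O)$, for $O$ open, since recovery sequences can be given the required support by composing with $F_\eta$. The infima used below are those of jointly Borel functions over Polish spaces, and so are measurable once the probability space is completed.

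Rectangles will be closed, parallel to the axes, and equipped with a horizontal or vertical direction. The two sides perpendicular to that direction are the {\it ends}. The {\it conductance} $\kappa(B)$ of a rectangle is the infimum of $\Gamma(u)(B)$ over those $u\in\cF$ that equal 0 and 1, respectively, on the closed half-planes beyond the ends. A {\it crossing} is a continuum in $Y\cap B$ meeting both ends. For a square $T$, let $tT$ be its concentric dilate, and let $\cp(T)$ be the infimum of $\cE(\phi)$ over $\phi$ equal to 1 on $T$ and 0 outside $2T$. In Lemma \ref{limit}, truncating recovery sequences gives
\begin{equation}\label{usc}
\limsup\kappa_n(B)\leq\kappa(B),\qquad\limsup\cp_n(T)\leq\cp(T).
\end{equation}

\begin{lemma}\label{cross}
If $\kappa(B)>0$ and $u\in\cF$, then some crossing $\gamma$ has $(\osc_\gamma u)^2\leq4\Gamma(u)(B)/\kappa(B)$.
\end{lemma}
\begin{proof}
Suppose no crossing has oscillation at most 2. For each $i\in\mathbb{Z}$, no component of $Y\cap B\cap\{|u-i|\leq1\}$ meets both ends. This set therefore splits into two disjoint compact sets, one missing each end. So there is $\chi_i\in\cF$ that is $\{0,1\}$-valued on it and equals 0 and 1 on the two half-planes. The function $v:=\sum_i\chi_i(1-|u-i|)^+$ is admissible for $\kappa(B)$. At each point of $Y\cap B$ it agrees with one of $0$, $1$, $\pm(u-i)$. By Lemma \ref{basic}, $\kappa(B)\leq\Gamma(v)(B)\leq\Gamma(u)(B)$. Now rescale $u$, and use compactness of the set of crossings.
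\end{proof}

\begin{lemma}\label{interp}
Let finitely many $\phi_i\in\cF$ satisfy $\phi_i\geq0$ and $\max_i\phi_i=1$ on $Y$, and set $O_i:=Y\cap\{\phi_i>0\}$. For each $f\in C(Y)$ there is $v\in\cF$ with
\[|v(x)-f(x)|\leq\max_{i:\,x\in O_i}\osc_{O_i}f\quad(x\in Y),\qquad\Gamma(v)\leq\sum_i(\osc_{O_i}f)^2\,\Gamma(\phi_i).\]
\end{lemma}
\begin{proof}
Put $v_i:=\inf_{O_i}f+\phi_i\osc_{O_i}f$. The function equal to $f\vee v_i$ on $O_i$ and to $f$ elsewhere is continuous on $Y$. Let $v$ be the maximum of these functions. Since $v_i\geq f$ where $\phi_i=1$, we have $v(x)=\max_{i:\,x\in O_i}v_i(x)$. Apply Lemma \ref{basic}.
\end{proof}

We next set up the geometry. Let $N\geq10^4$ and $H\geq10$ be integers, and put $\delta:=1/H$. The {\it cells} of {\it generation} $j$ are the closed squares of the grid $N^{-j}\mathbb{Z}^2$, and a {\it block} is a finite union of cells of one generation. The {\it tiles} of generation $j$ are the squares of $\delta N^{-j}\mathbb{Z}^2$. The {\it ring} of a tile $T$ is $7T\setminus\mathrm{int}\,5T$. A {\it bar} of $T$ is a union of consecutive tiles in one of the four sides of the ring, directed along that side. A {\it pinch} of a block is a corner at which exactly two of its cells meet, diagonally.

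Suppose $T$ lies in a block $A$ of the same generation. The {\it sector} $S_T$ is the union of the cells of $A$ that meet $\mathrm{int}\,7T$, omitting a cell that is attached to the cell of $T$ only at a pinch. In each side of the ring, the tiles lying in $S_T$ form a bar, if there are any. A {\it cage} for $T$ is the union of one crossing of each of these bars. It is connected, because the crossings intersect in the corner tiles. It also meets every path in $A$ that avoids the pinches and runs from $S_T\cap\mathrm{int}\,5T$ to $\partial(7T)$. To see this, extend the crossings through the interiors of the missing parts of the ring, obtaining crossings of all four sides.

The following lemma reduces oscillations without increasing the energy measure.

\begin{lemma}\label{smooth}
Let $A_J\supset\dots\supset A_{J'}\supset Y$, where $A_j$ is a block of generation $j$ with no pinch in $Y$. Let $\cT$ be a family of tiles, each lying in the block $A_j$ of its own generation. Suppose all bars of $T\in\cT$ that lie in that block have conductance at least $\kappa_T>0$. For every $u\in\cF$ there is $\tilde u\in\cF$ with $\Gamma(\tilde u)\leq\Gamma(u)$ such that:\\
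(a) $(\osc_{Y\cap S_T\cap4T}\tilde u)^2\leq64\,\Gamma(u)(\mathrm{ring\ of\ }T)/\kappa_T$ for each $T\in\cT$;\\
(b) for each $x\in Y$ there is $y\in Y$ with $\tilde u(x)=u(y)$ and $|x-y|\leq130N^{-J}$. If $x\notin\bigcup_{\cT}7T$, then $y=x$. If the component of $x$ in $Y$ has diameter greater than $N^{-J}$, then it contains $y$.
\end{lemma}
\begin{proof}
Let $U_j$ be $A_j$ with the pinches of all the blocks removed. Treat the generations in increasing order, each in 64 rounds, so that the squares $7T$ of one round are disjoint. For $T$ of generation $j$, apply Lemma \ref{cross} to the current function $v$. This gives a cage $\gamma$ for which the interval $I:=v(\gamma)$ obeys the bound in (a). Let $V\subset7T$ be the component of $U_j\setminus\gamma$ containing the connected set $U_j\cap S_T\cap\mathrm{int}\,5T$. On $V$, replace $v$ by its nearest point in $I$. The result is continuous on $U_j$, and by Lemma \ref{basic} the energy measure has not increased.

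This step does not increase the oscillation on any connected set $Z\subset U_j$. That is clear if $Z\subset V$ or $Z\cap V=\emptyset$. Otherwise $Z$ meets $\gamma$, so the interval $v(Z)$ meets $I$ and is mapped into itself. Hence the bound in (a) holds on $U_j\cap S_T\cap\mathrm{int}\,5T$ when generation $j$ is finished.

A round of generation $i$ replaces the value at $x\in Y$ by the value at a point of $Y$ joined to $x$ in $U_i$ by a path of diameter less than $10\delta N^{-i}$. The total displacement caused by generations after $j$ is less than $\delta N^{-j}/2$. This proves (a), and summing from $J$ gives the distance bound in (b). Finally, a component of diameter greater than $N^{-J}$ that meets $V$ must contain $\gamma$.
\end{proof}

\section{Renormalisation of random media}\label{secren}

In case (A), put $p_0:=1$ and $N:=M^k$ with $k$ large. In case (B), put $p_0:=p$, $k:=1$ and $N:=M$. Thus one generation consists of $k$ levels. The parameters are chosen in the order $p_0,\varepsilon_0,H,\Lambda_0,\Lambda_1,N$. In case (A) we then take $p$ so close to 1 that the probability of any deletion in the first $2k$ levels of a unit square is at most $e^{-N}$. The constants $c,C$ may depend on $p_0$ and $H$, but not on $N$ or on the ellipticity ratio $\Lambda$ below. Any further dependence is shown by a subscript. Set $q:=100$.

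We use two facts about site percolation. First, a process with a given finite range of dependence dominates Bernoulli percolation of any prescribed density below 1, provided its marginals are close enough to 1 \cite{LSS}. Fix $\varepsilon_0\in(0,1/2)$ so that a process of range 5 with marginals at least $1-6\varepsilon_0$ dominates a fixed supercritical Bernoulli process, even after each site is independently retained with probability $p_0$. Second, in a supercritical Bernoulli process, a rectangle of bounded aspect ratio and width $m$ has $cm$ disjoint open crossings with probability at least $1-Ce^{-cm}$ \cite[Theorem 11.1]{Kes}.

A {\it medium} is a family of random energies $\cE^A$ carried by $A$, indexed by the blocks of generation 0, with three properties. Its law is invariant under the symmetries of $\mathbb{Z}^2$, including translations. The subfamilies formed from disjoint sets of cells are independent. Lastly, for $O$ open,
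\begin{equation}\label{local}
\cE^A=\cE^{A'}\mbox{ on }C_c(O)\quad\mbox{whenever }A\cap O=A'\cap O.
\end{equation}
In a medium we write
\[\kappa(B):=\min_{A\supset B}\kappa^A(B),\qquad\cp(T):=\max_A\cp^A(T).\]
By (\ref{gamma}), (\ref{local}) and multiplication by cutoffs, these depend only on the cells meeting $B$ and $2T\setminus\mathrm{int}\,T$, respectively. We write $\kappa^\circ(B)$ and $\cp^\circ(T)$ for the values when $A$ contains a neighbourhood of $B$ or $2T$. Note that $\kappa(B)$ can only decrease if $B$ is narrowed, or if its ends are moved outwards to the nearest lattice lines.

The medium is {\it $(s,\Lambda)$-elliptic} if
\[P(\kappa([0,i]\times[0,1])<s/\Lambda)\leq\varepsilon_0\quad(i=1,2),\qquad\|\cp([0,1]^2)\|_q\leq\Lambda s,\]
the direction being horizontal. The {\it thinned} medium is $(\cE^{A\cap\omega})_A$, where $\omega$ contains each cell independently with probability $p_0$ and the intersection is taken cell by cell.

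\begin{lemma}\label{peierls}
Let lattice lines cut a lattice rectangle $B$ into a grid of boxes, with between $m$ and $10^4Hm$ boxes in each direction. Call a piece either a box, with either direction, or the union of two adjacent boxes, directed from one to the other. Suppose that $P(\kappa(D)<1/r_D)\leq\varepsilon_0$ for every piece $D$. Then
\[P\Big(\kappa(B)<cm^2\Big/\sum_Dr_D\Big)\leq Ce^{-cm}.\]
If the boxes are cells, the same conclusion holds for the thinned medium.
\end{lemma}
\begin{proof}
Call a box open if $\kappa(D)\geq1/r_D$ for all pieces containing it and, in the thinned case, it lies in $\omega$. With the stated probability, $cm$ disjoint open paths cross $B$. Let $u$ be admissible for $\kappa^A(B)$, and apply Lemma \ref{cross} to the pieces along one path. The crossings obtained form a connected set that meets both ends, so the sum of $2(r_D\Gamma(u)(D))^{1/2}$ over these pieces is at least 1. Sum over the paths and apply Cauchy--Schwarz.
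\end{proof}

For an upper bound, tile the plane by squares $P$ of side $L$, and let $T$ have side $mL$ with $m\geq100$. Apply Lemma \ref{interp} to a Lipschitz function equal to 1 on $1.4T$ and 0 outside $1.6T$. We obtain
\begin{equation}\label{capsum}
\cp^A(T)\leq Cm^{-2}\sum_{P\subset2T,\ P\cap A\neq\emptyset}\cp^A(P),
\end{equation}
with a test function equal to 1 on $1.3T$ and 0 outside $1.7T$. Now consider the thinning of a $(1,\Lambda)$-elliptic medium. Let $B$ have aspect ratio at most 10 and shorter side $L\geq100$, and let $T$ have side $L$. Lemma \ref{peierls} and (\ref{capsum}) give
\begin{equation}\label{apriori}
P(\kappa(B)<c/\Lambda)\leq Ce^{-cL},\qquad\|\cp(T)\|_q\leq C\Lambda.
\end{equation}
The next lemma closes the gap between these two bounds, away from the boundary of the block.

\begin{lemma}\label{homog}
Fix $\Lambda\geq1$ and $\varepsilon>0$, and let $L$ be a sufficiently large power of 2. For each $(1,\Lambda)$-elliptic medium there is a constant $\sigma\in[c/\Lambda,C\Lambda]$ such that, with probability at least $1-\varepsilon$, the thinned medium satisfies
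\[\kappa^\circ([0,iL]\times[0,L])\geq\sigma/9\quad(i=1,2),\qquad\cp^\circ([0,L]^2)\leq13\sigma.\]
\end{lemma}
\begin{proof}
Otherwise, take counterexamples with $L\to\infty$. Let $\cE_L$ be the thinned energy of $[-9L,9L]^2$, transported to $Y:=[-9,9]^2$. Along a subsequence we may suppose that $\cE_L$ $\Gamma$-converges almost surely, to $\cE$ say. By (\ref{apriori}), Chebyshev's inequality and Borel--Cantelli, two further statements hold almost surely. Every rational rectangle in $Y$ of aspect ratio at most 10 eventually has conductance at least $c/\Lambda$. In every rational square, the average capacity of the rescaled cells is eventually at most $2\Lambda$.

Lemmas \ref{interp} and \ref{limit} now show that $\cE$ is an energy, with $\Gamma(f)\leq C\Lambda\,\mathrm{Lip}(f)^2dx$ for Lipschitz $f$. By the chain rule, $\Gamma(u)=\nabla u\cdot a\nabla u\,dx$ for $u\in C^1$, where $a$ is a random symmetric matrix field bounded by $C\Lambda$. The restrictions of $a$ to squares at positive distance are independent. Subdividing a dyadic square therefore shows that the integral of $a$ over it has variance zero. By invariance under dyadic translations and the symmetries of the square, $a=\sigma\,\mathrm{Id}$ for a constant $\sigma$.

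Let $u\in\cF$. By (\ref{usc}), we may apply Lemma \ref{smooth} to $\cE$ with all tiles of one generation $J$. (In this proof that lemma is used with $10^4$ in place of $N$.) Then apply Lemma \ref{interp} to $\tilde u$, with the Dirichlet integral and Lipschitz cutoffs. As $J\to\infty$ we obtain $v_J\to u$ with $\int_Y|\nabla v_J|^2\leq C\Lambda\cE(u)$. Thus $\cF\subset H^1(Y)$ and $\sigma\geq c/\Lambda$. Smooth functions approximate $u$ both uniformly and in $H^1$, and hence, by lower semicontinuity, in energy. So $\Gamma(u)=\sigma|\nabla u|^2dx$ for all $u\in\cF$. In particular, (\ref{usc}) gives $\limsup\cp_L([0,1]^2)\leq12\sigma$.

Finally, let $u_L$ be $[0,1]$-valued and admissible for $B=[0,i]\times[0,1]$, with $\Gamma_L(u_L)(B)$ bounded. Multiply $u_L$ by a cutoff of bounded energy that is supported in $\{0<x_2<1\}$ and equals 1 on $\{1/5\leq x_2\leq4/5\}$. The product $g_L$ has bounded total energy. Apply Lemma \ref{smooth} with all tiles of generations $J$ to $J'(L)$, where $J$ is large and $J'(L)\to\infty$ slowly. The rings of $l$ nested tiles are disjoint, so one of them has energy $O(1/l)$. Hence the functions $\tilde g_L$ are asymptotically equicontinuous, and a subsequence converges uniformly, to $g$ say. On the strip $O:=\{1/4<x_2<3/4\}$ we have $g=0$ for $x_1\leq-1$ and $g=1$ for $x_1\geq3$. By Lemma \ref{limit},
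\[\sigma/8\leq\Gamma(g)(O)\leq\liminf\Gamma_L(u_L)(B).\]
The asserted bounds therefore hold with probability tending to one, a contradiction.
\end{proof}

The {\it renormalisation} of a medium is obtained as follows. Shrink the medium by the factor $N$, independently perform $k$ levels of Mandelbrot percolation in each unit cell, and assign to a block the energy of its retained part. Call a rectangle {\it standard} if its sides lie in $[\delta/1000,2]$. A medium is {\it regular with constant $\sigma$} if, for all standard rectangles $B$ and standard squares $T$,
\[P(\kappa(B)<\sigma/\Lambda_0)\leq e^{-\sqrt N},\qquad\big\|(\cp(T)-(\Lambda_0-1)\sigma)^+\big\|_q\leq\sigma N^{-1/2}.\]
Such a medium is $(\sigma,\Lambda_0)$-elliptic, and $P(\cp(T)>\Lambda_0\sigma)\leq N^{-50}$. The point of the following result is that $\Lambda_0$ does not depend on $\Lambda$.

\begin{proposition}\label{renorm}
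There is $\Lambda_0=\Lambda_0(p_0,H)$ with the following property. For every $\Lambda\geq1$ and all sufficiently large $N$, the renormalisation of any $(s,\Lambda)$-elliptic medium is regular, with a constant $\sigma\in[cs/\Lambda,C\Lambda s]$.
\end{proposition}
\begin{proof}
Take $s=1$, and choose $L$ and $\sigma$ by Lemma \ref{homog}, with $\varepsilon$ small in terms of $\Lambda$. We first work in the thinned medium, before shrinking. Put $m:=N/L$.

Let $B$ be a standard rectangle scaled up by $N$. After narrowing and lengthening it, cut it into $L\times L$ boxes and a last column of width in $[L,2L)$. For pieces disjoint from $\partial B$ we can use $\kappa^\circ$ in the proof of Lemma \ref{peierls}, with $r_D=9/\sigma$. For the other $O(m)$ pieces, (\ref{apriori}) allows $r_D=C\Lambda$. Hence, with probability at least $1-Ce^{-cm}$,
\[\kappa(B)\geq\frac{cm^2}{m^2/\sigma+m\Lambda}\geq c\sigma,\]
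provided $m\geq\Lambda^2$.

For capacities, we need only consider blocks $A$ made of squares of $N\mathbb{Z}^2$. In (\ref{capsum}), we then have $\cp^A(P)=\cp^\circ(P)$ unless $2P$ meets a line of that grid. Bound the $O(m)$ exceptional terms by $\cp(P)$. The resulting sum does not depend on $A$. Its terms have finite range of dependence and $L^q$ norm at most $C\Lambda$, and $E\cp^\circ(P)\leq13\sigma+C\Lambda\sqrt\varepsilon\leq14\sigma$. The upper bound for $\cp(T)$ thus has mean at most $C\sigma$. By the Marcinkiewicz--Zygmund inequality, it differs from its mean by at most $C\Lambda/m$ in $L^q$.

This proves case (B). In case (A), a deletion near $B$ or $T$ has probability at most $Ce^{-N}$, independently of the medium. On that event use the capacity bound in (\ref{apriori}), which covers all blocks.
\end{proof}

Run independent Mandelbrot percolations in all unit cells, and let $\xi$ denote the whole family of retention variables. For a block $A$ of generation $j$, define $K(A)$ and $G_n(A)$, $n\geq kj$, using only the deletions strictly inside its cells. Set
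\[\cE_n^A(u):=M^{-n}\int_{G_n(A)}|u'|^2ds.\]
The blocks of generation 0 give a medium $\cM_n$, whose renormalisation has the law of $\cM_{n+k}$.

\begin{corollary}\label{sigma}
There are constants $\sigma_n$, equal to 1 for $n<k$, such that $\cM_n$ is $(\sigma_n,\Lambda_0)$-elliptic for all $n$, and regular with constant $\sigma_n$ for $n\geq k$. They satisfy
\begin{equation}\label{decay}
\sigma_{n+k}\geq c\sigma_n,\qquad\sigma_{n+kj}\leq Cp^{kj}\sigma_n.
\end{equation}
\end{corollary}
\begin{proof}
For $n<k$, the network near a given cell is a full grid with high probability, and is always contained in one. Enlarging $\Lambda_0$ if necessary, $\cM_n$ is thus $(1,\Lambda_0)$-elliptic. Now iterate Proposition \ref{renorm}. For the last bound, apply Lemma \ref{interp} to a Lipschitz function of $x_1$ that is 0 for $x_1\leq1/3$ and 1 for $x_1\geq2/3$, using the retained cells of generation $j$. Retention of a cell is independent of its capacity. So the conductance of $[0,1]^2$ in $\cM_{n+kj}$ has mean at most $Cp^{kj}\sigma_n$. By ellipticity this mean is at least $c\sigma_{n+kj}$.
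\end{proof}

\section{The limiting energy}\label{secuniq}

For a cell $Q$, let $\xi_Q$ consist of the retention variables of the first $k$ levels inside $Q$. For a block $A$, let $A_j$ be its part retained at generation $j$. A {\it system} is a family of energies $\cE^A$, indexed by the blocks of all generations and defined jointly with $\xi$, such that:
\begin{itemize}
\item[(S1)] $\cE^A$ is carried by $K(A)$, $\cE^A=\cE^{A_j}$, and (\ref{local}) holds within each generation;
\item[(S2)] the joint law of the $\xi_Q$ and $\cE^A$ of generations at least $j$ is invariant under the symmetries of $N^{-j}\mathbb{Z}^2$;
\item[(S3)] the parts of the family in (S2) lying in disjoint sets of cells of generation $j$, together with the family of all $\xi_Q$ of earlier generations, are mutually independent.
\end{itemize}
After rescaling, each generation is a medium, and is the renormalisation of the next. The system is {\it regular} if generation $j$ is regular with some constant $s_j$, for every $j$. We take $N$ so large that Proposition \ref{renorm} applies with $\Lambda=\Lambda_1$, a constant fixed below. A system is then regular as soon as each generation is $(s,\Lambda_1)$-elliptic for some $s$.

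In a regular system, call a tile $T$ of generation $j$ {\it weak} if one of its bars has $\kappa<s_j/\Lambda_0$. Call it {\it good} if it is not weak and $\cp(2T)\leq\Lambda_0s_j$. We use the same terms for $\cE_n/\sigma_n$ and $j<\lfloor n/k\rfloor$, with constants $s_{n,j}:=\sigma_{n-kj}/\sigma_n$.

\begin{lemma}\label{good}
In a regular system, the following holds almost surely in every bounded region. For all large $J$, every nested sequence of tiles is good in at least $9J/10$ of the generations $J<j\leq2J$. The same holds for every limit in law of the sets of good tiles of $\cE_n/\sigma_n$.
\end{lemma}
\begin{proof}
A tile $T$ of generation $j$ fails to be good with probability at most $2N^{-50}$. By (S1), this event is determined by the $\xi_Q$ of generation $j$ and by the cells of generation $j+1$ at distance at least $\delta N^{-j}/4$ from $T$. The corresponding events for the descendants of $T$ are determined by the cells of generation $j+1$ within $N^{-j-1}$ of $T$. By (S3), the events along a nested sequence are therefore independent. There are $O(N^{4J})$ sequences to consider, and each fails with probability at most $2^J(2N^{-50})^{J/10}$. These bounds are summable in $J$, and they pass to limits in law.
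\end{proof}

We now take limits. Any sequence of integers has a subsequence along which $s_{n,j}\to s_j$ for each $j$, where $cp^{-kj}\leq s_j<\infty$ by (\ref{decay}). Pass to a further subsequence and a Skorokhod coupling, in which the environment at stage $n$ converges to $\xi$. We arrange that, almost surely, $\cE_n^A/\sigma_n$ $\Gamma$-converges to some $\cE^A$ and $G_n(A)\to K(A)$ for every block, and that the indicator of goodness of every tile converges.

\begin{lemma}\label{compact}
In this coupling, let $u_n$ be uniformly bounded, with $\cE_n^A(u_n)/\sigma_n$ bounded. Fix a large $J$, and form $\tilde u_n$ by Lemma \ref{smooth} from all good retained tiles of generations at least $J$. Then a subsequence of the $\tilde u_n$, suitably extended from $G_n(A)$, converges uniformly.
\end{lemma}
\begin{proof}
By Lemma \ref{good}, each $x\in K(A)$ lies in retained tiles $T$ of arbitrarily high generation $j$ that are good for all large $n$. Since $x$ is not a corner, $S_T\cap4T$ is a neighbourhood of $x$ in $A_j$. The oscillation of $\tilde u_n$ on its intersection with $G_n(A)$ is $O(s_j^{-1/2})$, and $s_j\to\infty$. The Arzel\`a--Ascoli argument and Tietze's theorem complete the proof.
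\end{proof}

\begin{proposition}\label{exist}
Every subsequential limit $(\cE^A)$ is a regular system.
\end{proposition}
\begin{proof}
A function vanishing on $K(A)$ is a uniform limit of functions vanishing on $G_n(A)$, so $\cE^A$ depends only on values on $K(A)$. Let $Q$ be a cell of generation $j$, and apply (\ref{capsum}) with the cells of the next generation. This gives functions equal to 1 on $1.3Q$ and 0 outside $1.7Q$. For all blocks of generation $j$, their normalised energies are bounded by one variable $V_n$, with $\|V_n\|_q\leq Cs_{n,j+1}\leq Cs_{n,j}$. Lemmas \ref{compact} and \ref{smooth}(b) give $\cp(Q)\leq\liminf V_n$, and so $\|\cp(Q)\|_q\leq Cs_j$.

In particular, the domain of $\cE^A$ separates points, and is dense by Stone--Weierstrass. By Lemma \ref{limit}, $\cE^A$ is an energy. The remaining parts of (S1)--(S3) pass to the limit, and so do the lower bounds on conductances, by (\ref{usc}). Thus generation $j$ is $(s_j,C_0)$-elliptic, with $C_0$ independent of $N$. We require $\Lambda_1\geq C_0$.
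\end{proof}

\begin{proposition}\label{compare}
There is $C_1$, independent of $N$, with the following property. If $\cE$ and $\cE'$ are regular systems defined with the same $\xi$, then for some deterministic $t\in(0,\infty)$, almost surely
\[C_1^{-1}t\,\cE^A\leq\cE'^A\leq C_1t\,\cE^A\quad\mbox{for all blocks }A.\]
\end{proposition}
\begin{proof}
Let $t_J$ be a median of the numbers $s_j'/s_j$, $J<j\leq2J$, and let $t\in[0,\infty]$ be a limit point of $t_J$. Fix $A$ and $u\in\cF^A$. Let $\cT$ consist of the retained tiles that are good for both systems and whose generation $j\in(J,2J]$ satisfies $s_j'\leq t_Js_j$. Let $\cT_i$ consist of those with exactly $i-1$ strict ancestors in $\cT$. For large $J$, Lemma \ref{good} shows that each $\cT_i$ with $i\leq J/4$ covers $K(A)$. Since $\sum_{T\in\cT}\Gamma^A(u)(7T)\leq64J\cE^A(u)$, one of these covers satisfies
\[\sum_{T\in\cT_i}\Gamma^A(u)(7T)\leq C\cE^A(u).\]
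Form $\tilde u$ from this cover by Lemma \ref{smooth}. For $T\in\cT_i$ of generation $j$, choose a $[0,1]$-valued function equal to 1 on $2T$ and 0 outside $4T$, of $\cE'^A$-energy at most $2\Lambda_0s_j'$. Its product with the indicator of $S_T$ is continuous on $K(A)$, and by Lemma \ref{basic} has no larger energy. Apply Lemma \ref{interp} to $\tilde u$ with these cutoffs. We obtain $v_J$ with
\[\cE'^A(v_J)\leq\sum_{T\in\cT_i}\frac{64\Lambda_0\,\Gamma^A(u)(7T)}{s_j}\,2\Lambda_0s_j'\leq C_1t_J\,\cE^A(u).\]
By Lemma \ref{smooth}(b), $v_J\to u$ uniformly on $K(A)$. Hence $\cE'^A(u)\leq C_1t\cE^A(u)$ if $t<\infty$. Exchanging the systems gives the other bound if $t>0$. If $t$ were 0 or $\infty$, one of the systems would vanish on a dense set, and hence identically, contradicting regularity.
\end{proof}

We now fix $\Lambda_1:=\max\{C_0,\Lambda_0,2C_1^2\Lambda_0\}$.

\begin{theorem}\label{thmE}
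There is a regular system $\cE_*$ that is a measurable function of $\xi$. Every regular system is almost surely equal to a deterministic multiple of $\cE_*$.
\end{theorem}
\begin{proof}
Couple two regular systems $\cE,\cE'$ so that they are conditionally independent given $\xi$. By (S3), the parts of either system in disjoint sets of cells are conditionally independent, and each conditional law depends only on the corresponding part of $\xi$. So the pair satisfies (S2) and (S3) jointly.

Let $t_-\leq t_+$ be the best deterministic constants such that, almost surely, $t_-\cE^A\leq\cE'^A\leq t_+\cE^A$ for all $A$. They are positive and finite by Proposition \ref{compare}. If they differ, choose $t<t_-$ with
\[\frac{t_+-t}{t_--t}=2C_1^2.\]
By Lemma \ref{basic}(c), $\cE'-t\cE$ is a system whose generation $j$ is $((t_--t)s_j,\Lambda_1)$-elliptic. It is therefore regular. Its best constants of comparison with $\cE$ have ratio $2C_1^2$, whereas Proposition \ref{compare} bounds that ratio by $C_1^2$. Thus $t_-=t_+$.

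Regular systems exist by Proposition \ref{exist}. For two conditionally independent copies of one of them, the constant of proportionality is 1, since the copies have the same non-trivial law. That system is therefore a function of $\xi$.
\end{proof}

\section{The resistance metric}\label{secres}

In this section $A=[0,1]^2$ is omitted from the notation, and $m:=\lfloor n/k\rfloor$. The decay in (\ref{decay}) is slow when $p$ is near 1, so we need sharper information on weak tiles than Lemma \ref{good} provides. The {\it weak tree} of $T$ consists of the tiles $T'\subset T$ of generation less than $m$ for which all tiles from $T$ down to $T'$ are weak.

\begin{lemma}\label{tree}
For every $n$, $T$ and $t\geq1$, the weak tree of $T$ has at least $t$ members with probability at most $e^{-t}$.
\end{lemma}
\begin{proof}
Fix one of the at most $(eN^2)^t$ trees of $t$ tiles rooted at $T$. Call a member $T'$ crowded if $9T'$ contains more than 200 members of the next generation. At most $81t/200$ members are crowded. So we can select $ct$ uncrowded members such that any two of a common generation $j$ are at distance at least $4N^{-j}$.

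Cut each bar of a selected member of generation $j$ lengthwise into 1000 strips. One of these lies at distance greater than $5N^{-j-1}$ from all members of generation $j+1$, since at most 400 strips are excluded. If the selected member is weak, one of its chosen strips has $\kappa<s_{n,j}/\Lambda_0$. This event has probability at most $Ce^{-\sqrt N}$. As in Lemma \ref{good}, the events for different selected members depend on disjoint sets of variables. The probability in question is thus at most $(eN^2)^t(Ce^{-\sqrt N})^{ct}\leq e^{-t}$.
\end{proof}

Consequently there is a tight sequence of random integers $J_n\geq1$ such that, for $j\geq J_n$, every tile of generation $j$ in $[0,1]^2$ has a weak tree of size at most $C_Nj$.

\begin{lemma}\label{modulus}
Let $J_n\leq J\leq m$. If $x$ and $y$ are joined in $G_n$ by a path of diameter at most $N^{-J}$, then $\sigma_nR_n(x,y)\leq C_NJ^2/s_{n,J}$.
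\end{lemma}
\begin{proof}
Start with the retained tiles of generation $J$ that meet the path. Whenever a tile $T$ of generation less than $m$ is weak, or $7T$ contains $x$ or $y$, replace it by its retained children. The final tiles cover the path. Call a tile a seed if it is an initial tile, or a child of a tile $T$ with $7T\cap\{x,y\}\neq\emptyset$. Each generation has at most $C_N$ seeds. Every final tile is a seed, or a child of a member of the weak tree of a seed.

Let $\cE_n(u)\leq\sigma_n$, and apply Lemma \ref{smooth} with the final tiles of generation less than $m$. The values at $x$ and $y$ are unchanged. For a final tile $T$ of generation $j$, the set $\tilde u(G_n\cap T)$ has length at most $C_Ns_{n,j}^{-1/2}$. For $j<m$ this is Lemma \ref{smooth}(a). For $j=m$ it holds because $T$ meets at most $C_N$ wires and $s_{n,m}=1/\sigma_n$. The image of the path under $\tilde u$ is an interval, and $s_{n,j}\geq cp^{-k(j-i)}s_{n,i}$ for $j\geq i$, by (\ref{decay}). Summing over seeds gives
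\[|u(x)-u(y)|\leq C_N\sum_{j=J}^mj\,s_{n,j}^{-1/2}\leq C_NJs_{n,J}^{-1/2},\]
where $C_N$ now also depends on $p$.
\end{proof}

Define
\[R(x,y):=\sup\{|u(x)-u(y)|^2:\ \cE_*(u)\leq1\},\qquad x,y\in\cC.\]
Recall that a metric is a {\it resistance metric} if its restriction to every finite set is the effective resistance of a network on that set \cite{Kig}. Uniform convergence of functions on $\cC_n^2$ to a continuous function on $\cC^2$ will mean convergence of their graphs in the Hausdorff metric.

\begin{theorem}\label{thmR}
Almost surely, $R$ is a resistance metric on $\cC$ inducing the Euclidean topology. There are constants $a_n$, not depending on the choice of $\cC$, such that $R_n/a_n\to R$ uniformly in probability. Moreover, $a_n\asymp1/\sigma_n$ and $a_{n+1}/a_n\to\rho\in[1/p,\infty)$.
\end{theorem}
\begin{proof}
Use the coupling of Section \ref{secuniq}, arranging also that $\cC_n\to\cC$ and that $J_n$ is eventually constant. By Theorem \ref{thmE}, the limiting system is $\cE_*/t$ for a constant $t$.

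Let $x\in\cC$, and take a good retained tile $T\ni x$ of large generation $j$. For large $n$, all points of $\cC_n$ near $x$ are joined within $7T$ to a cage for $T$, since $\cC_n$ leaves $7T$. Their $\sigma_nR_n$-distances are at most $C_Nj^2/s_{n,j}$, by Lemma \ref{modulus}. By compactness,
\begin{equation}\label{equi}
\lim_{r\to0}\limsup_n\ \sup\{\sigma_nR_n(x,y):\ x,y\in\cC_n,\ |x-y|\leq r\}=0.
\end{equation}
As $\cC_n$ is connected, its $\sigma_nR_n$-diameter stays bounded.

Let $x_n\to x$ and $y_n\to y$, with $x_n,y_n\in\cC_n$. Recovery sequences show that
\[\liminf\sigma_nR_n(x_n,y_n)\geq tR(x,y).\]
Conversely, take $u_n$ vanishing at $x_n$ and on $G_n\setminus\cC_n$, with $\cE_n(u_n)\leq\sigma_n$ and $u_n(y_n)^2=\sigma_nR_n(x_n,y_n)$. By Lemma \ref{compact}, the functions $\tilde u_n$ have uniform subsequential limits, and each limit $u$ has $\cE_*(u)\leq t$. By Lemma \ref{smooth}(b) and (\ref{equi}), $\limsup_n\sup_{\cC_n}|\tilde u_n-u_n|$ tends to zero as $J\to\infty$. Hence $\sigma_nR_n(x_n,y_n)\to tR(x,y)$.

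It follows that $R$ is finite and continuous, and that the convergence is uniform. Since the domain of $\cE_*$ is dense, $R(x,y)>0$ for $x\neq y$. So $R$ is a continuous metric on a compact set, and induces its topology. On finitely many distinct points, the conductances of the trace of $\cE_n/\sigma_n$ are bounded by the reciprocal resistances. A limit of these traces is a network with resistance $tR$. Thus $R$ is a resistance metric.

We have shown that every sequence has a subsequence along which $(\xi,\sigma_nR_n)\to(\xi,tR)$ in law, with $t$ independent of the choice of $\cC$. Because $R$ is a function of $\xi$, this convergence holds in probability on the original space. For one fixed choice of $\cC$, let $D_n$ and $D$ be the diameters for $R_n$ and $R$. For large $n$, define $a_n$ by $Ee^{-D_n/a_n}=Ee^{-D}$. Along each subsequence as above, $a_n\sigma_n\to t$. This proves that $a_n\asymp1/\sigma_n$ and $R_n/a_n\to R$.

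Finally, condition on only the lower left square being retained at level 1. Then $G_{n+1}$ is a scaled copy of a network with the law of $G_n$. Both $R_{n+1}/a_{n+1}$ and $R_{n+1}/a_n$ therefore converge to non-zero finite limits, so $a_{n+1}/a_n$ converges. Its limit is at least $1/p$ by (\ref{decay}).
\end{proof}

\section{The counting measure and the random walk}\label{secmeas}

In this section the constants $C$ do not depend on $H$, which will now be chosen. Let $n\geq k$ and $m:=\lfloor n/k\rfloor-1$. Pick $x$ uniformly from $Q_0:=[0,1]^2$, independently of $\xi$. Let $Q_j$, $j\leq m$, be the cell of generation $j$ containing $x$, and let $Q_{m+1}$ be the square of level $n$ containing $x$. For $i<j$, let $I_{ij}$ be the indicator that $Q_j$ is retained in $Q_i$ and is joined to $\partial Q_i$ in $G_n(Q_i)\cup Q_j$. Put $I_{jj}:=1$. For fixed $i,j$, these indicators are eventually decreasing in $n$.

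Let $\omega_j$ record the position of $Q_{j+1}$ in $Q_j$, and the retention variables strictly inside $Q_j$ but not strictly inside $Q_{j+1}$. The $\omega_j$ are independent, and $I_{ij}$ is a function of $\omega_i,\dots,\omega_{j-1}$. Define
\[\pi_n:=EI_{0,m+1},\qquad b_n:=M^{2n}\pi_n,\]
with $\pi_n:=1$ for $n<k$. For a cell $Q$ of generation $j\leq m$, let $Z_n(Q)$ count the vertices joined to $\partial Q$ in $G_n(Q)$. Then $W_n(Q):=Z_n(Q)/b_{n-kj}$ has mean one. Put $W_n(Q_{m+1}):=1$.

There is $\theta>0$, depending only on $p_0$, such that $EI_{01}\geq\theta$. Indeed, the open cells in the proof of Lemma \ref{peierls} dominate supercritical percolation, and an open path from $Q_1$ to $\partial Q_0$ forces $I_{01}=1$. In case (A) with $m=0$, it suffices that no deletion occurs.

Suppose every bar of every tile in a retained cell $Q$ of generation $j$ has a crossing in $G_n(A)$, where $A$ is the smallest block containing the bar. Cages of adjacent tiles of $Q$ intersect, so the cages form a connected set, which we call a {\it net}. Every path in the network that meets $Q$ and has diameter at least $10\delta N^{-j}$ meets the net.

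For $1\leq j\leq m$, let $E_j$ be the event that at least one of the following occurs:
\begin{itemize}
\item $Q_j$ is within $20\delta N^{-j+1}$ of $\partial Q_{j-1}$;
\item $Q_{j+1}$ is within $20\delta N^{-j}$ of $\partial Q_j$;
\item some bar of a tile in $Q_j$ has no crossing, in the above sense, that avoids $Q_{j+1}$.
\end{itemize}
This event depends only on $\omega_{j-1}$ and $\omega_j$. Regularity, applied to thin strips, gives $P(E_j)\leq\varepsilon:=C\delta$. Off $E_j$, the net of $Q_j$ joins a path arriving from inside to a path leaving outwards. Hence
\begin{equation}\label{factor}
I_{il}=I_{ij}I_{jl}\quad\mbox{off }E_j,\qquad i\leq j\leq l.
\end{equation}

\begin{lemma}\label{lace}
Let $i\geq1$, and let $F_i,\dots,F_{m+1}\in\{0,1\}$ satisfy $F_l=F_jI_{jl}$ off $E_j$, for $i\leq j<l$. Define $\Pi_i,\Pi_{i+1},\dots$ recursively by $F_l=\sum_{j=i}^l\Pi_jI_{jl}$. Then $|\Pi_l|\leq2^{l-i}\mathbf{1}_{E_i\cap\dots\cap E_{l-1}}$.
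\end{lemma}
\begin{proof}
The bound $2^{l-i}$ follows by induction. If $E_h$ does not occur and $l>h$, then (\ref{factor}) gives $F_l=F_hI_{hl}=\sum_{j=i}^h\Pi_jI_{jl}$. Inductively, $\Pi_l=0$ for all $l>h$.
\end{proof}

\begin{lemma}\label{mass}
If $H$ is large, then $t_n:=\pi_{n-k}/\pi_n$ lies in $[1,2/\theta]$ and converges, and $W_n(Q_0)$ converges in $L^2$. The variance of $W_n(Q_0)$ is bounded, uniformly in $n$, by a quantity that tends to zero as $H\to\infty$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{lace} with $i=1$ and $F_l=I_{0l}$, and integrate over $x$. This gives
\begin{equation}\label{renewal}
W_n(Q_0)=\sum_{j=1}^{m+1}\frac{\pi_{n-kj}}{\pi_n}\int\Pi_jW_n(Q_j)\,dx.
\end{equation}
Here $\Pi_1=I_{01}$, and $\Pi_j$ is independent of the variables strictly inside $Q_j$. Each $\Pi_j$ converges almost surely as $n\to\infty$. Since alternate events $E_j$ are independent, $P(\Pi_j\neq0)\leq\varepsilon^{(j-1)/2}$. Taking expectations,
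\[\frac1{t_n}=EI_{01}+\sum_{j=2}^{m+1}(E\Pi_j)\,t_{n-k}\cdots t_{n-k(j-1)}.\]
Clearly $t_n\geq1$. By induction $t_n\leq2/\theta$, provided $\sum_{i\geq1}(4\sqrt\varepsilon/\theta)^i\leq\theta/2$. If $d:=\limsup t_n-\liminf t_n$, the same identity gives
\[(\theta/2)^2d\leq d\sum_{i\geq1}i(2\sqrt\varepsilon)^i(2/\theta)^{i-1}.\]
So $d=0$ when $\varepsilon$ is small.

Next let $U(Q)$ be identically distributed variables, indexed by the possible values of $Q_j$, each determined by the variables strictly inside $Q$. We claim that the standard deviation of $\int\Pi_jU(Q_j)dx$ is at most $\eta_j\|U\|_2$, where
\[\eta_1:=C\sqrt\varepsilon,\qquad\eta_j:=(2\varepsilon^{1/4})^{j-1}\quad(j\geq2).\]
For $j\geq2$ this follows from Jensen's inequality and independence. For $j=1$, let $I'$ indicate that $Q_1$ is retained and joined in $G_n\cup Q_1$ to a point at distance $10\delta$ from it. In case (A), ignore the deletions of the first $k$ levels when defining $I'$. A net of $Q_0$ reaches $\partial Q_0$, so $P(I'\neq I_{01})\leq C\varepsilon$. Both indicators are independent of $U(Q_1)$, so replacing $I_{01}$ by $I'$ costs at most $C\sqrt\varepsilon\|U\|_2$ in $L^2$. The values of $I'U(Q_1)$ at points more than $30\delta$ apart are independent, so their integral has variance at most $C\delta^2\|U\|_2^2$. This proves the claim.

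The sum $\eta:=\sum_j(2/\theta)^j\eta_j$ tends to zero as $H\to\infty$. By (\ref{renewal}) and induction, $W_n(Q_0)$ has standard deviation at most $2\eta$. Now subtract (\ref{renewal}) for $n$ and $n'$. The coefficients converge, the tails of the series are uniformly small in $L^2$, and the difference has mean zero. Hence $\Delta:=\limsup_{n,n'\to\infty}\|W_n(Q_0)-W_{n'}(Q_0)\|_2$ satisfies $\Delta\leq\eta\Delta$, and so vanishes.
\end{proof}

\begin{theorem}\label{thmmu}
The measures $\mu_n/b_n$ converge weakly in probability to a finite measure $\mu$, whose support is almost surely $\cC$. Moreover, $b_{n+1}/b_n\to\lambda\in(1,\infty)$.
\end{theorem}
\begin{proof}
Fix $i\geq1$ and work on the event $\diam\cC>2N^{-i}$. For $l\geq i$, let $F_l$ indicate that $Q_l$ is retained and meets $\cC_n$. These indicators converge as $n\to\infty$, by monotonicity. They satisfy the hypothesis of Lemma \ref{lace}, by the argument for (\ref{factor}). So, for each cell $Q$ of generation $i$,
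\[\frac{\mu_n(Q)}{b_n}=\sum_{j=i}^{m+1}\frac{\pi_{n-kj}}{\pi_n}\int_Q\Pi_jW_n(Q_j)\,dx.\]
Each term converges in probability, by Lemma \ref{mass}. The event $E_i\cap\dots\cap E_{j-1}$ is independent of $W_n(Q_j)$, so the $j$th term has $L^1$ norm at most $(2/\theta)^j(2\sqrt\varepsilon)^{j-i}$. Thus $\mu_n(Q)/b_n$ converges in probability. As $i$ is arbitrary, $\mu_n/b_n$ converges to a finite measure $\mu$, which is carried by $\cC$.

To identify the support, let $j<m$ and call a cell $Q$ of generation $j$ heavy if two conditions hold. First, all bars of its tiles have crossings. Second, at least $b_{n-kj}/2$ of the vertices counted by $Z_n(Q)$ are further than $10\delta N^{-j}$ from $\partial Q$. The expected number of counted vertices within that distance of $\partial Q$ is at most $C\delta b_{n-kj}/\theta$. By Lemma \ref{mass}, a cell is therefore heavy with probability as close to one as we wish, if $H$ is large. Heaviness depends only on the cell and its neighbours.

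Fix $r>0$. A Peierls count shows that, except on an event of probability $CN^{2j}e^{-crN^j}$, every connected union of cells of diameter at least $r$ contains a heavy cell. If $\cC_n$ meets a retained heavy cell and $j$ is large, it contains a net of that cell, and hence $b_{n-kj}/2\geq N^{-2j}b_n/2$ of its vertices. Let $n\to\infty$ and then $j\to\infty$. Almost surely on $\{\diam\cC>4r\}$, every ball of radius $3r$ centred in $\cC$ has positive $\mu$-measure. Thus $\mu$ has support $\cC$.

The convergence of $b_{n+1}/b_n$ follows by the scaling argument of Theorem \ref{thmR}. Finally, $\lambda^k=N^2/\lim t_n\geq\theta N^2/2>1$.
\end{proof}

A compact resistance metric space with a finite measure of full support carries an associated Hunt process. We use the following theorem of Croydon \cite[Theorem 1.2 and Section 7]{Cro18}. Suppose such spaces, each with a root and a continuous map into $\mathbb{R}^2$, converge to another in the spatial Gromov--Hausdorff--Prokhorov sense. Then the images of their processes, started at the roots, converge in law in Skorokhod space.

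\begin{theorem}\label{thmX}
Let $X$ be the process associated with $(\cC,R,\mu)$, started from a measurably chosen point $o\in\cC$. Start $X^n$ from a vertex of $\cC_n$ nearest to $o$. Then the quenched law of $(X^n_{a_nb_nt})_{t\geq0}$ converges weakly, in probability, to the quenched law of $X$. The process $X$ has continuous paths.
\end{theorem}
\begin{proof}
Every subsequence has a further one along which Theorems \ref{thmR} and \ref{thmmu} hold almost surely. Match vertices of $\cC_n$ with nearby points of $\cC$. These correspondences have distortion tending to zero and asymptotically couple the measures, so they give spatial Gromov--Hausdorff--Prokhorov convergence. The process associated with $(R_n/a_n,\mu_n/b_n)$ is $X^n_{a_nb_nt}$, and the quoted theorem applies. Its jumps have length $M^{-n}$, so the limit is continuous.
\end{proof}

\section{The Hausdorff dimension of $\cC$}\label{secdim}

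By Theorem \ref{thmR}, all limit points of $s_{n,j}$ as $n\to\infty$ are comparable to $\rho^{kj}$, uniformly in $j$. Lemma \ref{modulus} bounds resistances from above, and the next lemma supplies a matching lower bound.

\begin{lemma}\label{lower}
For each $\eta>0$, almost surely for all large $j$, any $x,y\in\cC$ with $|x-y|>3N^{-j}$ satisfy $R(x,y)\geq\rho^{-kj}e^{-\eta j}$.
\end{lemma}
\begin{proof}
Fix $r\geq2$, and let $h_n$ be the $L^r$ norm of $\cp([0,1]^2)/\sigma_n$ in $\cM_n$. It is finite for each $n$. By (\ref{capsum}), (\ref{decay}) and the Marcinkiewicz--Zygmund inequality,
\[h_{n+ki}\leq C^i(1+C_rN^{-i}h_n),\qquad i\geq1.\]
Since $N>C$, we can choose $i$ with $C_r(C/N)^i\leq1/2$. Hence $\sup_nh_n<\infty$ for every $r$. If $x$ lies in a cell $Q$ and $y\notin2Q$, then $R_n(x,y)\geq1/\cp(Q)$. Take a union bound over the cells of generation $j$, and let $n\to\infty$. The asserted bound fails with probability $O(N^{2j}e^{-r\eta j})$, which is summable for large $r$.
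\end{proof}

\begin{theorem}\label{thmdim}
Almost surely,
\[\dim_H(\cC,R)=\frac{\log\lambda}{\log\rho},\qquad\dim_H(\cC,|\cdot|)=\frac{\log\lambda}{\log M}.\]
\end{theorem}
\begin{proof}
By Theorem \ref{thmmu}, along a subsequence of $j$, almost surely at most $\lambda^{kj+o(j)}$ tiles of generation $j$ meet $\cC$. This gives the Euclidean upper bound. Now use the coupling in the proof of Theorem \ref{thmR}, with $j$ large and $n$ much larger. Refine each of these tiles into retained descendants that are not weak. By Lemma \ref{tree}, at most $C_Nj$ descendants are needed for each. The points of $\cC_n$ in one descendant are joined through a cage, so by Lemma \ref{modulus} they form a set of $\sigma_nR_n$-diameter at most $C_Nj^2/s_{n,j}$. Letting $n\to\infty$, we cover $\cC$ by $\lambda^{kj+o(j)}$ sets of $R$-diameter at most $\rho^{-kj+o(j)}$. This gives the other upper bound.

For the lower bounds, work on the event $\diam\cC>2N^{-i}$. For a cell $Q$ of generation $j>i$ we have $\mu_n(Q)\leq I_{ij}Z_n(Q)$, with $I_{ij}$ evaluated at a point of $Q$. The two factors are independent. By monotonicity in $n$, the expected sum of $I_{ij}$ over all such cells is at most $N^{2i}b_{k(j-i)}$. Lemma \ref{mass} therefore gives
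\[\limsup_nE\sum_Q\Big(\frac{\mu_n(Q)}{b_n}\Big)^2\leq CN^{2i}b_{k(j-i)}\lambda^{-2kj}=\lambda^{-kj+o(j)}.\]
By Fatou's lemma and Borel--Cantelli, almost surely
\[(\mu\otimes\mu)(\{|x-y|\leq3N^{-j}\})\leq\lambda^{-kj+o(j)}.\]
With Lemma \ref{lower}, this shows that $\iint R(x,y)^{-s}\,d\mu\,d\mu<\infty$ for $s<\log\lambda/\log\rho$. Likewise, $\iint|x-y|^{-s}\,d\mu\,d\mu<\infty$ for $s<\log\lambda/\log M$. Since $\mu\neq0$, the energy criterion for Hausdorff dimension gives both lower bounds.
\end{proof}

\end{document}
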